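\documentclass[leqno,11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\Jac}{\overline{J}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Ques}{Question}
\newtheorem{ThmLetter}{Theorem}
\renewcommand{\theThmLetter}{\Alph{ThmLetter}}
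\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}

\title[Murphy's law for space curves]{Murphy's law for Hilbert schemes of points and compactified Jacobians of space curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Hilbert schemes of points on unions of lines through the origin of $\C^3$ have arbitrary singularities, and irreducible components of arbitrary stable birational type. The same holds for compactified Jacobians of rational curves in $\PP^3$ with one singular point, and for both moduli spaces on curves with a complete intersection singularity of embedding dimension four.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

An integral projective curve $C$ over $\C$ carries two closely related moduli spaces: the Hilbert scheme $\Hilb^m(C)$ of subschemes of length $m$, and the compactified Jacobian $\Jac(C)$ of torsion-free sheaves of rank one and fixed degree. If the singularities of $C$ are planar, both are integral local complete intersections \cite{AIK,BGS}. A single non-planar point makes $\Jac(C)$ reducible \cite{Rego,KK}, and in this case much less is known. Kass determined the components for singularities of finite representation type \cite{Kass12}. He also answered a question of D'Souza by constructing space curves whose compactified Jacobians have nilpotents of arbitrarily high order \cite{Kass15}.

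Recently, R\'ios Ortiz and Sendra Arranz \cite{RS} treated the union of the coordinate axes of $\C^n$. Its Hilbert schemes are reduced, their components are birational to products of symmetric powers and Grassmannians, and their singularities are governed by polyhedral complexes. They ask whether a combinatorial description persists for more than $n$ lines in $\C^n$ \cite[Question 1]{RS}.

At the other extreme from such a description lies \emph{Murphy's law} \cite{Vakil}, the statement that a class of moduli spaces exhibits every singularity. For points in affine spaces of large dimension, Erman proved it for the locus of homogeneous ideals \cite{Erman}, and Jelisiejew proved it up to retraction for the whole Hilbert scheme \cite{Jel20}. In this work we prove that Murphy's law already holds for curves, starting from the first embedding dimension in which it is possible.

By a \emph{pointed scheme} we mean a scheme of finite type over $\C$ with a closed point. Two pointed schemes $(X,p)$ and $(Y,q)$ are \emph{stably isomorphic} if, for some $n$ and $n'$, the pointed schemes $(X\times\A^n,(p,0))$ and $(Y\times\A^{n'},(q,0))$ have isomorphic Zariski open neighbourhoods. We then say that $(X,p)$ \emph{appears on} $Y$. This equivalence relation implies smooth equivalence in the sense of \cite{Vakil}.

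\begin{ThmLetter}\label{thm:A}
For every pointed scheme $(X,p)$ there is a finite union $C$ of lines through the origin of $\A^3$ such that $(X,p)$ appears on $\Hilb^m(C)$ for all sufficiently large $m$. The same holds for an integral rational curve in $\PP^3$ whose only singular point is analytically isomorphic to the vertex of $C$.
\end{ThmLetter}

Thus the question of \cite{RS} has a negative answer for arbitrary configurations of lines, already in $\C^3$. The curves of Theorem \ref{thm:A} need not be Gorenstein, so their Hilbert schemes need not be smooth over their compactified Jacobians. A second construction handles the latter.

\begin{ThmLetter}\label{thm:B}
For every pointed scheme $(X,p)$ there is an integral rational curve $C\subset\PP^3$ such that $(X,p)$ appears on $\Jac(C)$. The curve has exactly one singular point, which is analytically isomorphic to the vertex of a union of lines in $\A^3$.
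\end{ThmLetter}

By the results on planar singularities recalled above, the number three cannot be lowered in either theorem. Since stable isomorphism is Zariski local, the theorems also have global content. Taking $X$ integral, we find that \emph{every variety is stably birational to an irreducible component of the compactified Jacobian of a rational space curve}, and likewise for Hilbert schemes. Other choices of $X$ give components of any multiplicity, embedded components, and arbitrary local configurations of components.

One might suspect that this behaviour is caused by the large number of equations of the curves. Our third result shows that three equations are enough.

\begin{ThmLetter}\label{thm:C}
For every pointed scheme $(X,p)$ there is an integral rational curve $C\subset\PP^4$, whose only singular point is a complete intersection of embedding dimension four, such that $(X,p)$ appears on $\Jac(C)$ and on $\Hilb^m(C)$ for all sufficiently large $m$.
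\end{ThmLetter}

All three theorems rest on a construction in the plane, which gives a statement of independent interest.

\begin{ThmLetter}\label{thm:D}
Every pointed scheme appears on $\Hilb^m(W)$ for some $m$ and some finite subscheme $W\subset\A^2$ supported at the origin.
\end{ThmLetter}

To prove Theorem \ref{thm:D}, we observe that the conditions for a homogeneous complete intersection in two variables to contain a given form of its socle degree are linear in the terms of a recurrent sequence. For a sparse recurrence, these terms include all monomials of degree at most two in its coefficients. We then transfer the result to curves in three ways: by lifting a planar ideal to a configuration of lines, by placing the ideal of $W$ in one column of a Hilbert--Burch matrix, and by packing all the equations of $W$ into a single one with the hard Lefschetz theorem.

Several tools come from earlier work. The plan of producing singularities among homogeneous ideals, and then comparing with the full Hilbert scheme by excluding tangent vectors of negative degree, is due to Erman and Jelisiejew \cite{Erman,Jel19,Jel20}. Kass \cite{Kass15} used the Hilbert--Burch matrix to compute the length one quotients of the dualizing sheaf, and then applied the Abel map. Our proof of Theorem \ref{thm:B} follows this route in arbitrary length. Radical liftings go back to \cite{Hartshorne}; see \cite{Roitman,BCGR} for codimension two.

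\subsection*{Structure of the paper}
Section \ref{sec:weights} gives a criterion for a Hilbert scheme to be locally the product of its homogeneous locus and an affine space. Section \ref{sec:plane} proves Theorem \ref{thm:D}. Section \ref{sec:lines} constructs the lines of Theorem \ref{thm:A}. In Section \ref{sec:global} we pass to projective curves, finish the proof of Theorem \ref{thm:A}, and prove Theorem \ref{thm:B}. Section \ref{sec:ci} proves Theorem \ref{thm:C}, and Section \ref{sec:questions} lists the cases that we leave open. Three auxiliary lemmas are proved in Appendix \ref{app}.

\subsection*{Notations}
The base field is $\C$, and ``near a point'' refers to the Zariski topology.
\begin{itemize}
\item $P=\C[x,y]$, with its standard grading.
\item $\fm$: the ideal of the origin in the polynomial ring under discussion.
\item $\V(J)$: the subscheme defined by an ideal $J$.
\item $\Quot^m(\cF)$: the scheme of quotients of length $m$ of a coherent sheaf $\cF$.
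\item $\omega_C$: the dualizing sheaf of a reduced curve $C$.
\end{itemize}
Hilbert and Quot schemes always carry their full scheme structure. Such a scheme is \emph{punctual} near a point if a power of $\fm$ annihilates the universal quotient over a neighbourhood of that point.

\section{The local Hilbert scheme and its weights}\label{sec:weights}

Let $S=\C[x_1,\dots,x_n]$, graded by assigning a non-negative integer degree to each variable. Let $\cB$ be a set of $m$ monomials which is closed under division. The ideals modulo which $\cB$ is a basis form an affine open subscheme $U_\cB\subset\Hilb^m(\A^n)$; see \cite[Chapter 18]{MS}. For $f\in S$, define functions $[f:\nu]$ on $U_\cB$ by the congruence
\[
f\equiv\sum_{\nu\in\cB}[f:\nu]\,\nu
\]
modulo the universal ideal. These functions generate the coordinate ring of $U_\cB$. This ring is $\Z$-graded, with $[f:\nu]$ of \emph{weight} $\deg\nu-\deg f$ when $f$ is homogeneous. Inside $U_\cB$, the Hilbert scheme of $\V(f_1,\dots,f_r)$ is the zero scheme of the functions $[f_j:\nu]$.

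The tangent space at an ideal $I\in U_\cB$ is $\Hom_S(I,S/I)$. We normalize this identification so that, for $f\in I$, the differential of $[f:\nu]$ sends $\varphi$ to the coefficient of $\nu$ in $\varphi(f)$. If $I=(x_1^{a_1},\dots,x_n^{a_n})$, we take for $\cB$ the monomials outside $I$ and call $U_\cB$ the \emph{chart of $I$}. Complete intersections are unobstructed, so this chart is smooth at $I$. A tangent vector is given by arbitrary values $\varphi(x_i^{a_i})\in S/I$, and the functions $[x_i^{a_i}:\nu]$ form a regular system of parameters.

\begin{Def}\label{def:plus}
Let $U=\Spec R$, where $R$ is a finitely generated $\Z$-graded $\C$-algebra. We denote by $U^+$ the subscheme defined by the functions of negative weight, and by $U^0$ the subscheme defined by the functions of nonzero weight. The coordinate ring of $U^+$ is non-negatively graded and its part of weight zero is the coordinate ring of $U^0$. This gives a retraction $\pi\colon U^+\to U^0$.
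\end{Def}

For $U=U_\cB$, the scheme $U^0$ parametrizes homogeneous ideals. Over $U^+$, the universal ideal contains every form whose degree exceeds the degrees of all elements of $\cB$. The next statement is a variant, for zero schemes in a smooth ambient space, of the negative tangent criterion of \cite{Jel19}.

\begin{Prop}\label{prop:weights}
Let $U$ be as in Definition \ref{def:plus}, smooth at a closed point $o\in U^0$. Let $H=\bigoplus H_i$ be a finite-dimensional graded vector space. Let $\varepsilon\colon U\to H$ be a morphism with $\varepsilon(o)=0$ whose components in $H_i$ have weight $i$. Put
\[
Y=\varepsilon^{-1}(0),\qquad Y^0=Y\cap U^0,\qquad \Phi=d\varepsilon_o\colon T_oU\to H.
\]
Assume that $\Phi$ is injective in negative degrees and surjective in positive degrees. Let $\xi_1,\dots,\xi_N$ be homogeneous functions of positive weight whose differentials restrict to a basis of the dual of $(\ker\Phi)_{>0}$. Then $Y\subset U^+$ near $o$, and $(\pi,\xi)$ identifies a neighbourhood of $o$ in $Y$ with a neighbourhood of $(o,0)$ in $Y^0\times\A^N$.
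\end{Prop}

\begin{proof}
By Lemma \ref{lem:BB}(1), the ideal of $U^+$ is generated near $o$ by the local parameters of negative weight. The components of $\varepsilon$ of negative weight lie in this ideal. By the injectivity assumption, their differentials span the same space as the differentials of those parameters. By Nakayama's lemma they generate the ideal, so $Y\subset U^+$ near $o$.

Let $U'\subset U^+$ be the zero scheme of the components of $\varepsilon$ of positive weight. By the surjectivity assumption, $U'$ is smooth at $o$, and the positive part of its tangent space is $(\ker\Phi)_{>0}$. Moreover $(U')^+=U'$ and $(U')^0=U^0$. By Lemma \ref{lem:BB}(2), the map $(\pi,\xi)$ identifies $U'$ with $U^0\times\A^N$ near $o$. The remaining components of $\varepsilon$ have weight zero. On $U'$ they are the pullbacks of the equations of $Y^0$ in $U^0$.
\end{proof}

We shall apply Proposition \ref{prop:weights} to the chart of $I=(x_1^{a_1},\dots,x_n^{a_n})$ and to the Hilbert scheme of $\V(f_1,\dots,f_r)$, for homogeneous $f_j\in I$. In this situation
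\[
H=\bigoplus_j(S/I)(\deg f_j),\qquad \Phi(\varphi)=(\varphi(f_1),\dots,\varphi(f_r)).
\]

\section{Hilbert schemes of fat points in the plane}\label{sec:plane}

From now on we fix a pointed scheme $(X,p)$. We may assume that $X$ is affine and that $p$ is the origin. A product of two variables can be replaced by a new variable, at the cost of a quadratic equation. Repeating this operation, we may assume that
\[
X=\V(q_1,\dots,q_c)\subset\A^n=\Spec\C[s_1,\dots,s_n],\qquad n\geq1,
\]
where the $q_j$ have degree at most two and no constant term.

Choose positive \emph{even} integers $e_1<\dots<e_n$ such that $3e_1>2e_n$ and the sums $e_i+e_j$ with $i\leq j$ are pairwise distinct. For instance, one can take $e_i=2^{n+1}+2^i$. Set
\[
E=\{e_1,\dots,e_n\},\quad a=e_n,\quad b=2a+6,\quad \ell=a+b-2,\quad I=(x^a,y^b),\quad A=P/I.
\]
The monomials of degree $\ell$ are
\[
\mu_i=x^{a-1+i}y^{b-1-i},\qquad 1-a\leq i\leq 2a+5.
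\]
The monomial $\mu_0$ spans the socle of $A$. All the other $\mu_i$ lie in $I$, and $\fm^{\ell+1}\subset I$.

\begin{Def}\label{def:V}
To a polynomial $q=\sum_ic_is_i+\sum_{i\leq j}c_{ij}s_is_j$ we attach the form
\[
F_q=\sum_ic_i\,\mu_{e_i}+\sum_ic_{ii}\,\mu_{2e_i}+\tfrac12\sum_{i<j}c_{ij}\,\mu_{e_i+e_j}.
\]
Define vector spaces $V_0\subset V_1\subset V\subset I_\ell$ by
\begin{align*}
V_0&=\langle\mu_i:\ 1-a\leq i\leq a,\ i\neq0,\ i\notin E\rangle_\C,\\
V_1&=V_0+\langle F_{q_1},\dots,F_{q_c}\rangle_\C,\\
V&=V_1\oplus\langle\mu_{2a+3},\mu_{2a+5}\rangle_\C.
\end{align*}
Finally, let $\fa=(y^b)+(V)+\fm^{\ell+1}\subset I$ and $W=\V(\fa)\subset\A^2$.
\end{Def}

The two last monomials of $V$ are included for use in Section \ref{sec:lines}. We first exclude tangent vectors of negative degree.

\begin{Lem}\label{lem:negative}
If $\varphi\in\Hom_P(I,A)$ is homogeneous of negative degree and vanishes on $V_0$, then $\varphi=0$.
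\end{Lem}

\begin{proof}
Put $\alpha=\varphi(x^a)$ and $\beta=\varphi(y^b)$. Multiplication by a monomial causes no cancellation between distinct monomials of $A$, so we may examine the monomials of $\alpha$ and $\beta$ separately.

The $\mu_i$ with $i<0$ span $y^bP_{a-2}$. Hence $\beta P_{a-2}=0$ in $A$. A monomial occurring in $\beta$ has degree less than $b$, so it divides $\mu_0$ with a cofactor of degree greater than $a-2$. It is therefore not killed by $P_{a-2}$. Thus $\beta=0$.

Suppose that $x^iy^j$ occurs in $\alpha$, so that $i+j<a$. Let $k$ be the odd element of $\{j,j+1\}$. Then $1\leq k\leq a-i$ and $k\notin E$, so $\mu_k\in V_0$. But $\varphi(\mu_k)=x^{k-1}y^{b-1-k}\alpha$ contains the monomial $x^{i+k-1}y^{b-1-k+j}$, which is nonzero in $A$. This contradiction gives $\alpha=0$.
\end{proof}

Let $U\subset\Hilb^{ab}(\A^2)$ be the chart of $I$, and let $o=[I]$. An ideal in $U^0$ contains unique forms
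\begin{equation}\label{eq:forms}
x^a-\sum_{i=1}^a\sigma_i\,x^{a-i}y^i,\qquad y^b-\sum_{i=1}^{a-1}\tau_i\,x^iy^{b-i}.
\end{equation}
The functions $\sigma_i,\tau_i$ are the parameters of weight zero, so $(\sigma,\tau)\colon U^0\to\A^{2a-1}$ is \'etale at $o$. It is also injective near $o$. Indeed, there the forms \eqref{eq:forms} are coprime, so they generate an ideal of colength $ab$, which must be the given one. We may therefore identify $U^0$ with $\A^{2a-1}$ near $o$. Consider the linear subspace
\[
\Lambda=\{\tau=0,\ \sigma_i=0\text{ for }i\notin E\},
\]
and identify it with $\A^n$ by $s_i=\sigma_{e_i}$.

For $F\in P_\ell$, the only function $[F:\nu]$ of weight zero is $[F:\mu_0]$. Write $h_i$ for the restriction of $[\mu_i:\mu_0]$ to $U^0$.

\begin{Lem}\label{lem:zero}
The functions $h_i$ with $\mu_i\in V_0$ have independent differentials at $o$ and define $\Lambda$ near $o$. On $\Lambda$ we have $[F_q:\mu_0]=q$, and $h_i=0$ for every odd $i$.
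\end{Lem}

\begin{proof}
On $\Lambda$ the ideal contains $y^b$, so $h_i=0$ for $i<0$. Also $h_0=1$. Multiplying the first form of \eqref{eq:forms} by $x^{i-1}y^{b-1-i}$, we obtain the recurrence $h_i=\sum_j\sigma_jh_{i-j}$ for $1\leq i\leq b-1$. Hence, on $\Lambda$,
\[
\sum_{i=0}^{b-1}h_i\zeta^i\equiv\sum_{k\geq0}\bigl(s_1\zeta^{e_1}+\dots+s_n\zeta^{e_n}\bigr)^k\pmod{\zeta^b}.
\]
Only even powers of $\zeta$ occur on the right. The terms with $k\geq2$ have degree greater than $a$ in $\zeta$, and those with $k\geq3$ have degree greater than $2a$. It follows that $h_i$ vanishes on $\Lambda$ if $i$ is odd or if $\mu_i\in V_0$. Since the sums $e_i+e_j$ are distinct, it also follows that
\[
h_{e_i}=s_i,\qquad h_{2e_i}=s_i^2,\qquad h_{e_i+e_j}=2s_is_j\quad(i<j).
\]
This gives $[F_q:\mu_0]=q$.

The description of differentials in Section \ref{sec:weights} gives $dh_i=d\sigma_i$ for $1\leq i\leq a$ and $dh_{-i}=d\tau_i$ for $1\leq i\leq a-1$ at $o$. So the differentials of the $h_i$ with $\mu_i\in V_0$ form a basis of the conormal space of $\Lambda$ at $o$. As these functions vanish on $\Lambda$, they generate its ideal near $o$.
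\end{proof}

Theorem \ref{thm:D} is contained in the following statement.

\begin{Thm}\label{thm:plane}
The pointed scheme $(\Hilb^{ab}(W),[I])$ is stably isomorphic to $(X,p)$.
\end{Thm}

\begin{proof}
Apply Proposition \ref{prop:weights} to the generators of $\fa$ given by $y^b$, a basis of $V$, and the monomials of degree $\ell+1$. The map $\Phi$ is injective in negative degrees by Lemma \ref{lem:negative}. Since $A$ vanishes in degrees above $\ell$, only the generator $y^b$ contributes to the positive part of $H$. The value $\varphi(y^b)$ is arbitrary, so $\Phi$ is surjective in positive degrees.

By Lemma \ref{lem:zero}, the space $V_0$ cuts out $\Lambda$ in $U^0$, and the forms $F_{q_j}$ cut out $X$ in $\Lambda$. The remaining generators impose no condition on $\Lambda$. Hence $(Y^0,o)$ and $(X,p)$ have isomorphic neighbourhoods.
\end{proof}

\begin{Ex}\label{ex:double}
For $X=\V(s^2)\subset\A^1$ we can take $e_1=2$. Then $I=(x^2,y^{10})$ and
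\[
V=\langle y^{10},\ x^2y^8,\ x^5y^5,\ x^8y^2,\ x^{10}\rangle_\C.
\]
The line $\Lambda$ consists of the ideals $(x^2-sy^2,y^{10})$. Modulo such an ideal $x^5y^5\equiv s^2xy^9$, while the other four monomials vanish.
\end{Ex}

\section{From fat points to configurations of lines}\label{sec:lines}

Nilpotents occur as soon as a fourth line is added to the three axes, which is the first case proposed in \cite{RS}.

\begin{Ex}\label{ex:four}
Let $C=\V(x^2-z^2,y^2-z^2)$, a union of four general lines through the origin of $\A^3$. A chart of $\Hilb^2(\A^3)$ consists of the subschemes
\[
(x,y,z)=(c_1+\alpha\epsilon,\ c_2+\beta\epsilon,\ c_3+\epsilon),\qquad\epsilon^2=\delta.
\]
Where $\alpha\beta(\alpha^2-1)(\beta^2-1)(\alpha^2-\beta^2)\neq0$, the equations of $\Hilb^2(C)$ reduce to $\alpha c_1=\beta c_2=c_3$ and $\delta=c_3^2=0$. So the plane of tangent directions at the origin is a component of $\Hilb^2(C)$ of multiplicity two.
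\end{Ex}

To obtain $(X,p)$, we look for lines whose union meets the plane $z=0$ in the scheme defined by
\[
K=(V)+\fm^{\ell+1}\subset P.
\]
We must prevent subschemes from leaving this plane. The monomials $\mu'=\mu_{2a+3}=x^{3a+2}y^2$ and $\mu''=\mu_{2a+5}=x^{3a+4}$ serve this purpose. Note that $(P/K)_{\ell-1}=P_{\ell-1}$ and that $\dim A_{\ell-1}=2$.

\begin{Lem}\label{lem:theta}
There is $\theta\in\Hom_P(K,P/K)_{-1}$ such that the classes of $\theta(\mu')$ and $\theta(\mu'')$ form a basis of $A_{\ell-1}$.
\end{Lem}

\begin{proof}
On $K_\ell=V$, set $\theta(V_1)=0$, $\theta(\mu')=x^{a-2}y^{b-1}$ and $\theta(\mu'')=x^{a-1}y^{b-2}$. The monomials $x\mu',y\mu',x\mu'',y\mu''$ are distinct. Send them to the classes of $x\theta(\mu'),y\theta(\mu'),x\theta(\mu''),y\theta(\mu'')$, and send all other monomials of degree at least $\ell+1$ to zero. Elements of $P_1V_1$ have degree at most $3a$ in $x$, so they involve none of these four monomials. Hence $\theta$ commutes with multiplication by $x$ and $y$ on $K_\ell$. In higher degrees there is nothing to check, because $P/K$ vanishes in degrees above $\ell$.
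\end{proof}

The property in Lemma \ref{lem:theta} is open. Lemma \ref{lem:lifting} therefore provides a homomorphism $\theta$ with this property, and a union $C$ of lines through the origin of $\A^3$, whose ideal $J$ contains no nonzero form of degree less than $\ell$ and satisfies
\[
J_\ell=\{\widetilde F:F\in V\},\qquad\widetilde F\equiv F+z\,\theta(F)\pmod{z^2}.
\]
In particular $J$ is contained in $\widetilde I=(x^a,y^b,z)$.

\begin{Thm}\label{thm:lines}
The pointed scheme $(\Hilb^{ab}(C),[\widetilde I\,])$ is stably isomorphic to $(X,p)$, and $\Hilb^{ab}(C)$ is punctual near $[\widetilde I\,]$.
\end{Thm}

\begin{proof}
Let $\widetilde U$ be the chart of $\widetilde I$, with the standard grading. We apply Proposition \ref{prop:weights} to homogeneous generators of $J$. They have degree at least $\ell$, so $H$ has no positive part.

Let $\varphi\in\Hom(\widetilde I,A)$ and $\gamma=\varphi(z)$. For $F\in V$ we have $\varphi(\widetilde F)=\varphi(F)+\gamma\,\theta(F)$. Since $\mu'$ and $\mu''$ lie in $I^2$, this gives
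\begin{equation}\label{eq:tilt}
\varphi(\widetilde{\mu'})=\gamma\,\theta(\mu'),\qquad\varphi(\widetilde{\mu''})=\gamma\,\theta(\mu'').
\end{equation}
Suppose that $\varphi$ has negative degree and kills $J$. Then $\gamma$ is a constant, and it vanishes by \eqref{eq:tilt}. So $\varphi$ kills $V$, and $\varphi=0$ by Lemma \ref{lem:negative}. Thus Proposition \ref{prop:weights} applies. The inclusion $Y\subset\widetilde U^+$ gives punctuality.

It remains to compute $Y^0$. Local parameters on $\widetilde U^0$ are $\sigma$, $\tau$ and the functions $\gamma_1=[z:x]$, $\gamma_2=[z:y]$. The subscheme $\gamma_1=\gamma_2=0$ is the scheme $U^0$ of Section \ref{sec:plane}, and on it $[\widetilde F:\mu_0]=[F:\mu_0]$. By Lemma \ref{lem:zero}, the functions $[\widetilde F:\mu_0]$ with $F\in V_0$ define near $[\widetilde I\,]$ a smooth subscheme $\widetilde\Lambda$, with local parameters $s_1,\dots,s_n,\gamma_1,\gamma_2$, in which $\gamma_1=\gamma_2=0$ defines $\Lambda$.

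The functions $[\widetilde{\mu'}:\mu_0]$ and $[\widetilde{\mu''}:\mu_0]$ vanish on $\Lambda$, because $2a+3$ and $2a+5$ are odd. Their differentials are given by \eqref{eq:tilt} with $\gamma\in A_1$. The pairing $A_1\times A_{\ell-1}\to A_\ell$ is perfect, so these differentials span the same space as $d\gamma_1$ and $d\gamma_2$. Hence the two functions cut out $\Lambda$ in $\widetilde\Lambda$ near $[\widetilde I\,]$. The remaining equations of weight zero restrict to $q_1,\dots,q_c$ on $\Lambda$, so $Y^0$ is isomorphic to $X$ near the given points.
\end{proof}

The number of lines is $\binom{\ell+2}{2}-\dim V$. In Example \ref{ex:double} it is $61$.

\begin{Rem}
The subschemes of $C\times\A^d$ which project isomorphically onto a subscheme of $C$ form an open subset of $\Hilb^m(C\times\A^d)$, and this subset is a vector bundle over $\Hilb^m(C)$. Hence every pointed scheme also appears for configurations of linear subspaces of codimension two in $\A^{d+3}$; compare \cite[Question 2]{RS}.
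\end{Rem}

\section{From the local to the global moduli spaces}\label{sec:global}

The compactified Jacobian is related to quotients of the dualizing sheaf by the following theorem of Altman and Kleiman \cite[Theorem 8.4(v)]{AK}. \emph{If $C$ is an integral projective curve of arithmetic genus $g$ and $m\geq2g-1$, then the Abel map $\Quot^m(\omega_C)\to\Jac(C)$, which sends a quotient to its kernel, is a Zariski locally trivial $\PP^{m-g}$-bundle.} The degree of the sheaves is immaterial, since it can be changed by twisting with a smooth point.

We first show that these Quot schemes contain the Hilbert scheme of any homogeneous fat point of $\A^3$, up to a vector bundle.

\begin{Prop}\label{prop:omega}
Let $\fb\subset S=\C[x,y,z]$ be a homogeneous $\fm$-primary ideal. There is a finite union $C$ of lines through the origin of $\A^3$ such that, for every $m$, the scheme $\Quot^m(\omega_C)$ has an open subscheme isomorphic to a vector bundle over $\Hilb^m(\V(\fb))$. The ideal $\fb$ annihilates the universal quotient over this open subscheme.
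\end{Prop}

\begin{proof}
Let $F_1,\dots,F_r$ be homogeneous generators of $\fb$, of degrees $d_1,\dots,d_r$. Then $r\geq3$. Choose $d$ with $\fm^d\subset\fb$, and let $G_{ji}$ be general forms of degree $d_j+d$. Note that $G_{ji}\in\fm\fb$. Consider the $r\times(r-1)$ matrix
\[
B=\begin{pmatrix}F_1&G_{11}&\cdots&G_{1,r-2}\\ \vdots&\vdots&&\vdots\\ F_r&G_{r1}&\cdots&G_{r,r-2}\end{pmatrix},
\]
and let $C\subset\A^3$ be defined by its maximal minors.

The first column vanishes nowhere on $\PP^2$, so the cokernel $\mathcal Q$ of $\cO\to\bigoplus_j\cO(d_j)$ is a vector bundle of rank $r-1$. The other columns give $r-2$ general members of a space of sections which generates $\mathcal Q(d)$. In characteristic zero, the locus where such sections become dependent has codimension two and is generically reduced \cite[Lemma 5.2]{EH}. It is thus a finite reduced subscheme of $\PP^2$, and away from the origin $C$ is the cone over it. By the Hilbert--Burch theorem \cite[Theorem 20.15]{Eisenbud}, the sequence
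\[
0\longrightarrow S^{r-1}\overset{B}{\longrightarrow}S^r\longrightarrow S\longrightarrow\cO_C\longrightarrow0
\]
is exact and $C$ is a Cohen--Macaulay curve. Hence $C$ is a reduced union of lines. Dualizing the sequence, we see that $\omega_C$ has generators $\eta_0,\dots,\eta_{r-2}$ and relations $F_j\eta_0+\sum_iG_{ji}\eta_i=0$.

Let $Q\subset\Quot^m(\omega_C)$ be the open subscheme where the image of $\eta_0$ generates the quotient. A point of $Q$ with values in a ring $R$ consists of an $R$-point $Z$ of $\Hilb^m(\A^3)$ and elements $t_1,\dots,t_{r-2}\in\cO_Z$ such that
\begin{equation}\label{eq:quot}
F_j+\sum_iG_{ji}t_i=0\quad\text{in }\cO_Z,\qquad 1\leq j\leq r.
\end{equation}
If $\fb\cO_Z=0$, then \eqref{eq:quot} holds for all $t_i$. So $Q$ contains, as a closed subscheme, the vector bundle $Q'$ over $\Hilb^m(\V(\fb))$ with fibres $\cO_Z^{r-2}$.

Now let $R$ be the local ring of $Q$ at a point of $Q'$, and let $Z$ be the universal family over $R$. The ring $\cO_Z$ is finite over $R$ and its closed fibre is supported at the origin. Hence it is local, and $\fm\cO_Z$ lies in its maximal ideal. By \eqref{eq:quot} we have $\fb\cO_Z\subset\fm\fb\cO_Z$, so $\fb\cO_Z=0$ by Nakayama's lemma. Thus $Q'$ and $Q$ have the same local ring at each point of $Q'$, and $Q'$ is open.
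\end{proof}

Let $C\subset\A^n$ be a reduced curve which is singular at the origin, with $n\geq3$. Identify the normalization of $\widehat\cO_{C,0}$ with the product of the completed local rings of $\PP^1$ at finitely many points. The rational functions whose expansions at these points lie in $\widehat\cO_{C,0}$ form the local ring of an integral projective curve $\overline C$ with normalization $\PP^1$ \cite[Chapter IV]{Serre}. This curve has one singular point, with completed local ring $\widehat\cO_{C,0}$. In any projective embedding, its secant lines and tangent spaces sweep out a set of dimension at most $n$. Hence a general projection embeds $\overline C$ in $\PP^n$.

\begin{Lem}\label{lem:global}
Let $(\cF,\overline\cF)$ be either $(\cO_C,\cO_{\overline C})$ or $(\omega_C,\omega_{\overline C})$. Assume that $\Quot^m(\cF)$ is punctual near a point $q$. Then $(\Quot^m(\cF),q)$ appears on $\Quot^{m+d}(\overline\cF)$ for every $d\geq0$.
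\end{Lem}

\begin{proof}
The completions of $\cF$ and $\overline\cF$ at the singular points are isomorphic. For the dualizing sheaves, this is the uniqueness of the canonical module. So $\Quot^m(\cF/\fm^k\cF)$ is a closed subscheme of both $\Quot^m(\cF)$ and $\Quot^m(\overline\cF)$. For $k$ large it coincides with the first scheme near $q$. Deformations of $q$ over Artinian local rings depend only on the completions. Hence it also has the same completed local ring at $q$ as the second scheme, and so coincides with it near $q$. Let $\Omega$ be a common open neighbourhood of $q$ in the three schemes.

Adding a quotient supported on the smooth locus defines a morphism
\[
\Omega\times\Sym^d(\overline C_{\mathrm{sm}})\longrightarrow\Quot^{m+d}(\overline\cF).
\]
It is injective, and it is \'etale because quotients with disjoint supports deform independently. It is therefore an open immersion. Finally, $\Sym^d(\overline C_{\mathrm{sm}})$ is open in $\Sym^d(\PP^1)=\PP^d$.
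\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Take the curve $C$ of Theorem \ref{thm:lines}. Then $(X,p)$ appears on $\Hilb^{ab}(C)$, at a point near which this scheme is punctual. Adding points on one of the lines, away from the origin, shows as above that $(X,p)$ appears on $\Hilb^m(C)$ for all $m\geq ab$. Lemma \ref{lem:global} gives the same statement for $\overline C\subset\PP^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Apply Proposition \ref{prop:omega} to $\fb=\fa S+(z)$. By Theorem \ref{thm:plane}, the pointed scheme $(X,p)$ appears on $\Quot^{ab}(\omega_C)$, at a point near which this scheme is punctual. By Lemma \ref{lem:global} it appears on $\Quot^m(\omega_{\overline C})$ for all $m\geq ab$. For $m$ large, this scheme is a Zariski locally trivial projective bundle over $\Jac(\overline C)$.
\end{proof}

\section{Complete intersections}\label{sec:ci}

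The scheme $W$ has many equations, while a complete intersection curve in $\A^4$ has three. We shall write the equations of $W$ as the coefficients of one polynomial in three auxiliary variables, and afterwards eliminate one of these variables.

Let $F_1,\dots,F_r$ generate $\fa$. Set
\[
k=r+4,\qquad D=\C[u,v,w]/(u^k,v^k,w^k),\qquad L=u+v+w.
\]
The algebra $D$ is the cohomology ring of $(\PP^{k-1})^3$. By the hard Lefschetz theorem, the map $L^j\colon D_i\to D_{i+j}$ is injective if $2i+j\leq3k-3$ and surjective if $2i+j\geq3k-3$; see \cite{Stanley}.

\begin{Lem}\label{lem:lefschetz}
The map $L^r\colon D_i\to D_{i+r}$ is injective for $i\leq k$ and surjective for $i>k$. For $i=k$ its cokernel has dimension $r$.
\end{Lem}

\begin{proof}
The first assertion follows from $2k+r=3k-4$. By Poincar\'e duality, $\dim D_{k+r}=\dim D_{k+1}$. So the cokernel has dimension
\[
\Bigl(\tbinom{k+3}{2}-9\Bigr)-\Bigl(\tbinom{k+2}{2}-3\Bigr)=k-4=r.\qedhere
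\]
\end{proof}

Choose forms $g_1,\dots,g_r\in\C[u,v,w]$ of degree $k+r$ such that
\begin{equation}\label{eq:split}
D_{k+r}=L^rD_k\oplus\C g_1\oplus\dots\oplus\C g_r.
\end{equation}
For $\lambda\in\C$, let $\Sigma_\lambda\subset\A^5=\Spec\C[x,y,u,v,w]$ be defined by
\[
f_0=y^b-\lambda v,\qquad f_1=u^k,\qquad f_2=v^k,\qquad f_3=w^kL^r+\sum_{j=1}^rF_j(x,y)\,g_j(u,v,w).
\]
Put $m=abk^3$.

\begin{Prop}\label{prop:packing}
For all but finitely many $\lambda$, the scheme $\Hilb^m(\Sigma_\lambda)$ has a point near which it is punctual, and at which it is stably isomorphic to $(\Hilb^{ab}(W),[I])$.
\end{Prop}

\begin{proof}
Give $x,y$ degree $0$ and $u,v,w$ degree $1$. Let $\widehat U$ be the chart of
\[
\widehat I=(x^a,y^b,u^k,v^k,w^k),
\]
whose quotient ring is $A\otimes D$. Regard $\lambda$ as a coordinate of weight $1$ on $\widehat U\times\A^1$, and let $o=([\widehat I\,],0)$. The functions $[f_j:\nu]$ are homogeneous, since both terms of $[y^b:\nu]-\lambda[v:\nu]$ have weight $\deg\nu$. Let $Y$ be their zero scheme. Its fibre over $\lambda\in\A^1$ is open in $\Hilb^m(\Sigma_\lambda)$.

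We first verify the hypotheses of Proposition \ref{prop:weights}. A tangent vector $\varphi$ to $\widehat U$ is given by its values $\alpha,\beta,\gamma_u,\gamma_v,\gamma_w\in A\otimes D$ on the five generators of $\widehat I$. On such a vector,
\begin{equation}\label{eq:Phi}
\Phi(\varphi)=\Bigl(\beta,\ \gamma_u,\ \gamma_v,\ \gamma_wL^r+\sum_j\varphi(F_j)g_j\Bigr),
\end{equation}
and $\varphi(F_j)$ depends only on $\alpha$ and $\beta$. If $\varphi$ has degree $i$, then $\alpha,\beta\in A\otimes D_i$ and $\gamma_u,\gamma_v,\gamma_w\in A\otimes D_{k+i}$. For $i<0$ we have $\alpha=\beta=0$, so \eqref{eq:Phi} is injective by Lemma \ref{lem:lefschetz}. For $i>0$ the same lemma shows that \eqref{eq:Phi} is surjective. The direction of $\lambda$ has degree $1$, so both hypotheses hold.

Surjectivity was obtained without using the direction of $\lambda$. Hence $d\lambda$ is nonzero on $(\ker\Phi)_1$, and we may take $\xi_1=\lambda$. We obtain an isomorphism $Y\cong Y^0\times\A^N$ near $o$, under which $\lambda$ is the first coordinate of $\A^N$.

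Next we compute $Y^0\subset\widehat U^0$. The products $Z\times\Spec D$, with $Z$ in the chart $U$ of $I$, form a closed subscheme of $\widehat U^0$ isomorphic to $U$. It is smooth at $[\widehat I\,]$, with tangent space $\gamma_u=\gamma_v=\gamma_w=0$. The equations of weight zero coming from $f_3$ form a function with values in $A\otimes D_{k+r}$. Using \eqref{eq:split}, write this function as $\psi+\sum_j\psi_jg_j$, with $\psi$ taking values in $A\otimes L^rD_k$ and $\psi_j$ in $A$. On $U$ we have
\[
\psi=0,\qquad\psi_j=\sum_\nu[F_j:\nu]\,\nu,
\]
and the equations coming from $f_1$ and $f_2$ vanish. By \eqref{eq:Phi}, the differentials of these last equations and of $\psi$ are $\gamma_u$, $\gamma_v$ and $\gamma_wL^r$. Since $L^r$ is injective on $D_k$, these differentials span the conormal space of $U$ in $\widehat U^0$. So $f_1$, $f_2$ and $\psi$ cut out $U$ near $[\widehat I\,]$. The remaining equations say that $y^b,F_1,\dots,F_r$ vanish on $Z$. Thus $Y^0=\Hilb^{ab}(W)$ near $[I]$.

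Let $\mathcal Z$ be the universal family over a small neighbourhood of $o$ in $Y$. This neighbourhood lies in $\widehat U^+\times\A^1$, so $(u,v,w)^{3k-2}\cO_{\mathcal Z}=0$. It is mapped by $\pi$ into $\Hilb^{ab}(W)$, so for $F\in\fa$ the functions $[F:\nu]$ with $\deg\nu=0$ vanish on it. Therefore
\[
(x,y)^{\ell+1}\cO_{\mathcal Z}\subset\fa\,\cO_{\mathcal Z}\subset(u,v,w)\cO_{\mathcal Z},
\]
and a power of $\fm$ annihilates $\cO_{\mathcal Z}$.

For all but finitely many $\lambda$, this neighbourhood contains the point $([I],\lambda,0,\dots,0)$ of $Y^0\times\A^N$. Near that point, $\Hilb^m(\Sigma_\lambda)$ is punctual and isomorphic to $\Hilb^{ab}(W)\times\A^{N-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Choose $\lambda\neq0$ as in Proposition \ref{prop:packing}. Substituting $v=y^b/\lambda$ identifies $\Sigma_\lambda$ with a subscheme $\V(f_1',f_2',f_3')$ of $\A^4$, where $f_j'\in\fm^2$. By Proposition \ref{prop:packing} and Theorem \ref{thm:plane}, the pointed scheme $(X,p)$ appears on its Hilbert scheme, at a point $[Z]$ near which the universal family is annihilated by some $\fm^d$.

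Let $p_1,p_2,p_3$ be general forms of degree $2d$, and put
\[
C=\V(f_1'+p_1,\ f_2'+p_2,\ f_3'+p_3)\subset\A^4.
\]
Forms of degree $2d$ take arbitrary values at any point other than the origin. So the total space of this family is smooth away from the origin, of dimension one more than the space of triples $(p_1,p_2,p_3)$. By generic smoothness, $C\setminus\{0\}$ is smooth of dimension one or empty. Since $C$ contains the origin and has three equations, it is a complete intersection curve. It is Cohen--Macaulay and generically reduced, hence reduced. Its embedding dimension at the origin is four.

By Lemma \ref{lem:determinacy}, the schemes $\Hilb^m(C)$ and $\Hilb^m(\Sigma_\lambda)$ coincide near $[Z]$. By Lemma \ref{lem:global}, the pointed scheme $(X,p)$ appears on $\Hilb^{m'}(\overline C)$ for all $m'\geq m$. The sheaf $\omega_{\overline C}$ is invertible, so $\Hilb^{m'}(\overline C)\cong\Quot^{m'}(\omega_{\overline C})$. The Abel map now shows that $(X,p)$ appears on $\Jac(\overline C)$.
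\end{proof}

\section{Future questions}\label{sec:questions}

Theorems \ref{thm:A}--\ref{thm:C} leave one case between planar curves and Murphy's law undecided.

\begin{Ques}
Does Murphy's law hold for complete intersection curves of embedding dimension three?
\end{Ques}

Example \ref{ex:four} shows that nilpotents occur there. The method of Section \ref{sec:ci} meets a numerical obstacle: at the ideal $(x^k,y^k,z^k)$ the tangent vectors of degree $-1$ form a space of dimension $3k(k+1)/2$, on which two homogeneous equations impose at most $2\lceil3k^2/4\rceil$ conditions.

The lines in our constructions depend on $X$, and we have no control over the branches in Theorem \ref{thm:C}. This suggests two further problems.

\begin{Ques}
Which singularities appear for general configurations of lines? Does Murphy's law hold for unibranch space curves?
\end{Ques}

\appendix

\section{Auxiliary commutative algebra}\label{app}

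The first lemma is the affine case of the theorem of Bia{\l}ynicki-Birula \cite{BB}. We include a proof because we need the statement for prescribed coordinates.

\begin{Lem}\label{lem:BB}
Let $U$ be as in Definition \ref{def:plus}, smooth at a closed point $o\in U^0$. Choose a regular system of parameters at $o$ consisting of homogeneous functions.
\begin{enumerate}
\item Near $o$, the scheme $U^+$ is defined by the parameters of negative weight, and $U^0$ by those of nonzero weight.
\item Let $\xi_1,\dots,\xi_N$ be the parameters of positive weight. Then $(\pi,\xi)\colon\pi^{-1}(\Omega)\to\Omega\times\A^N$ is an isomorphism for some neighbourhood $\Omega$ of $o$ in $U^0$.
\end{enumerate}
\end{Lem}

\begin{proof}
In the completed local ring, a function of weight $i$ is a power series in the parameters all of whose monomials have weight $i$. If $i\neq0$, each of these monomials involves a parameter whose weight has the same sign as $i$. Since completion is faithfully flat, (1) follows.

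Let $R=\bigoplus_{i\geq0}R_i$ be the coordinate ring of $U^+$. The $\xi_j$ span the fibre at $o$ of the finite $R_0$-module $R_{>0}/R_{>0}^2$. After inverting an element of $R_0$ which does not vanish at $o$, we may assume that they generate this module and, by (1), that $R_0$ is a domain. Induction on the weight shows that the polynomial ring $R_0[\xi_1,\dots,\xi_N]$ surjects onto $R$. It is a domain, and by (1) both rings have the same dimension at $o$. So the surjection is an isomorphism.
\end{proof}

The existence of radical liftings in two variables is classical \cite{Roitman,BCGR}. We need in addition some control of their first order terms.

\begin{Lem}\label{lem:lifting}
Let $K\subset P$ be a homogeneous ideal of finite colength $N$ which contains no nonzero form of degree less than $\ell$. Let $\Theta$ be a nonempty open subset of $\Hom_P(K,P/K)_{-1}$. Then there are $\theta\in\Theta$ and a union of $N$ lines through the origin of $\A^3$, with ideal $J$, such that $J_i=0$ for $i<\ell$ and reduction modulo $z$ is an isomorphism $J_\ell\to K_\ell$. The inverse sends $F$ to a form congruent to $F+z\,\theta(F)$ modulo $z^2$.
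\end{Lem}

\begin{proof}
Let $K_0$ be an initial ideal of $K$, and let $\cB$ be the set of monomials outside $K_0$. The chart $U=U_\cB\subset\Hilb^N(\A^2)$ contains $K$ and $K_0$, and it is smooth by Fogarty's theorem \cite{Fogarty}. Let $U^-$ be defined by the functions of positive weight. Modulo an ideal $K'\in U^-$, a form of degree $i$ is congruent to a combination of elements of $\cB$ of degree at most $i$. The retraction $\pi\colon U^-\to U^0$ sends $K'$ to its ideal of top degree forms. By Lemma \ref{lem:BB}, applied with the opposite grading, $\pi$ is a locally trivial bundle of affine spaces.

The radical ideals form an open subset of $U^-$. Its image in $U^0$ is open and stable under the torus $(\C^*)^2$. This image contains $K_0$: for $x^iy^j\in K_0$, the polynomial
\[
x(x-1)\cdots(x-i+1)\cdot y(y-1)\cdots(y-j+1)
\]
vanishes on the $N$ exponent vectors of the elements of $\cB$, as in \cite{Hartshorne}. Since $K_0$ lies in the closure of the torus orbit of $K$, the image also contains $K$. So a general point of the affine space $\pi^{-1}(K)$ is a radical ideal.

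Use the homogeneous coordinates of Lemma \ref{lem:BB}(2) to identify $\pi^{-1}(K)$ with its tangent space $\Hom_P(K,P/K)_{<0}$. All these coordinates have negative weight, so functions of weight $-1$ are linear and equal to their own differentials. Choose a radical ideal $K'\in\pi^{-1}(K)$ whose component of degree $-1$ is $-\theta$ with $\theta\in\Theta$. Then $K'$ contains no nonzero polynomial of degree less than $\ell$, and its elements of degree at most $\ell$ are of the form
\[
F+\theta(F)+(\text{terms of degree at most }\ell-2),\qquad F\in K_\ell.
\]
Take for $J$ the homogenization of $K'$ with respect to $z$.
\end{proof}

The last lemma says that a punctual open subset of a Hilbert scheme is unaffected by perturbing the equations in high order.

\begin{Lem}\label{lem:determinacy}
Let $[Z]$ be a point of $\Hilb^m(\V(f_1,\dots,f_r))\subset\Hilb^m(\A^n)$ near which $\fm^d$ annihilates the universal family. If $p_1,\dots,p_r\in\fm^{2d}$, then this scheme coincides with $\Hilb^m(\V(f_1+p_1,\dots,f_r+p_r))$ near $[Z]$.
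\end{Lem}

\begin{proof}
Let $R$ be the local ring of $\Hilb^m(\A^n)$ at $[Z]$, and let $M$ be the coordinate ring of the universal family over $R$. Fix a basis of the free $R$-module $M$. The ideals $\mathfrak c,\mathfrak c'\subset R$ of the two Hilbert schemes are generated by the coefficients of the $f_j$ and of the $f_j+p_j$, respectively. By hypothesis $\fm^dM\subset\mathfrak cM$, so $\fm^{2d}M\subset\mathfrak c^2M$. Thus the coefficients of the $p_j$ lie in $\mathfrak c^2$. It follows that $\mathfrak c=\mathfrak c'+\mathfrak c^2$, and $\mathfrak c=\mathfrak c'$ by Nakayama's lemma.
\end{proof}

\end{document}
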